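\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\tf}{\tilde f}
\newcommand{\te}{\tilde e}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\SPP}{\mathsf{SPP}}
\newcommand{\PP}{\mathsf{PP}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

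\begin{document}

\title{Irreducible characters for the queer Lie superalgebra and the permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the irreducible characters in the BGG category $\cO$ of the queer Lie superalgebra $\q(n)$ are not given by a Kazhdan--Lusztig algorithm, nor by any other signed combinatorial formula, unless the counting hierarchy collapses. This follows from an unconditional construction. To each integer matrix we attach, in polynomial time, a simple highest weight module and a product of translation functors which annihilates the module exactly when the permanent of the matrix is zero. The construction is carried out for quiver Hecke algebras of type $C$ in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

The supercharacter rings of the basic classical Lie superalgebras were determined by Sergeev and Veselov \cite{SV}. Hoyt and Reif \cite{HR} showed that the Duflo--Serganova functor \cite{DS} acts on these rings by restriction of functions, and they found the kernel and the image of this map. Reif \cite{Re} later described the ring of the queer Lie superalgebra $\q(n)$. Results of this kind make it easy to apply a functor to a given character, but they do not tell us the characters of the simple modules. Finding those, for all simple highest weight modules, is the irreducible character problem.

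For semisimple Lie algebras the solution is the algorithm of Kazhdan and Lusztig \cite{KL}: one writes down an explicit bar involution and passes to its canonical basis. Brundan \cite{Br1} conjectured a solution of the same form for $\mathfrak{gl}(m|n)$, which was proved in \cite{CLW,BLW}. Bao and Wang \cite{BW,Ba} found one for $\mathfrak{osp}(m|2n)$.

For $\q(n)$, the characters of finite-dimensional simple modules are known \cite{PS,Br2}; see also \cite{Se}. The problem in category $\cO$ has remained open. It reduces to blocks of three types \cite{Ch}. Those of type $A$ are governed by Brundan's polynomials for $\mathfrak{gl}(m|n)$ \cite{BD1}, while those of types $B$ and $C$ have integer and half-integer weights, respectively. The canonical bases of types $B$ and $C$ are the obvious candidates here, but computations of Tsuchioka show that they lack the necessary positivity (see \cite{CKW,BD2}). Brundan and Davidson \cite{BD2} proved a conjecture of Cheng, Kwon and Wang \cite{CKW} which expresses the half-integer characters through a categorically defined basis of Webster \cite{We}. No algorithm of Kazhdan--Lusztig type is known for that basis. This leaves the question whether some other bar involution, or some other combinatorial rule, gives the characters.

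In this paper, we answer this question in the negative, under a standard hypothesis of complexity theory. Our main result is unconditional (Theorem \ref{thm:main}). Given an integer matrix $A$, we construct in polynomial time two simple modules $L$ and $S$ over some $\q(n)$ and a product $E_w$ of translation functors such that
\[
E_wL\cong\begin{cases}S&\text{if }\per A\neq0,\\ 0&\text{if }\per A=0,\end{cases}
\]
where $\per A$ is the permanent of $A$. So the irreducible characters of $\q(n)$ detect exact cancellation in an arbitrary signed count.

Translation functors act on characters by an elementary rule. Hence a formula for the irreducible characters as a signed count of combinatorial objects would give a formula of the same kind for the indicator function of $\per A\neq0$. We deduce that no such formula exists unless the counting hierarchy collapses to the class $\SPP$ (Theorem \ref{thm:gap}). A Kazhdan--Lusztig algorithm always produces a signed count, so it is excluded as well, whatever its bar involution (Corollary \ref{cor:KL}). Running time is not the issue, since a signed count may have exponentially many terms. We use only half-integer weights. This is enough to settle the question for $\q(n)$, but we prove nothing about the blocks of type $B$ on their own.

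The proof takes place in quiver Hecke algebras of type $C$. We express certain weight multiplicities of simple modules as ranks of multiplication operators on the cohomology of a product of flag varieties, and we arrange for the operator to be $\pm\per A$ times the class of a point. Minus signs enter through the factorization $x^2-x'^2=(x-x')(x+x')$ at the long simple root. The idea of planting a prescribed number from Schubert calculus in a form of rank at most one is taken from Williamson \cite{Wi}, who used it to produce torsion in type $A$. Kashiwara \cite{Ka} observed that characters of simple modules can jump with the parameters of a quiver Hecke algebra. Our computations with deformed induced modules follow standard methods \cite{KR,KKK,EM}. The use of complexity classes to exclude combinatorial formulas follows Ikenmeyer, Pak and Panova \cite{IPP}, who excluded positive formulas for squares of characters of symmetric groups.

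\section{Preliminaries}

\subsection{The queer Lie superalgebra}

We work over $\C$, and $n$ is always even. The Lie superalgebra $\q(n)\subset\mathfrak{gl}(n|n)$ consists of the block matrices $\left(\begin{smallmatrix}X&Y\\Y&X\end{smallmatrix}\right)$. Let $\delta_1,\dots,\delta_n$ be the standard weights, with positive roots $\delta_s-\delta_t$ for $s<t$. For $a\in\Z^n$, put $\lambda_a=\sum_t(a_t-\frac12)\delta_t$. Let $M(a)$ be the Verma module induced from a simple module of weight $\lambda_a$ over the Cartan subalgebra, and let $L(a)$ be its simple quotient. We do not distinguish a module from its parity shift.

Write $b\le a$ if $\lambda_a-\lambda_b$ is a sum of positive roots. This means that $a$ and $b$ have the same sum and that each partial sum of $b$ is at most the corresponding partial sum of $a$. The matrix
\[
m(a,b)=[M(a):L(b)]
\]
is unitriangular for this order. We denote its inverse by $\ell$, so that $\ch L(a)=\sum_b\ell(a,b)\ch M(b)$.

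\subsection{Quiver Hecke algebras}

Fix $r\ge2$ and call the elements of $I=\{0,\dots,r-1\}$ \emph{colours}. They label the simple roots of type $C_r$, where $\alpha_0$ is long and the short roots have square length $2$. Put $Q_{ii}=0$ and $Q_{ji}(y,y')=Q_{ij}(y',y)$, where
\[
Q_{01}(y,y')=y-y'^2,\qquad Q_{i,i+1}(y,y')=y-y'\ \ (i\ge1),\qquad Q_{ij}=1\ \ (j>i+1).
\]
The quiver Hecke algebra $R_d$ of \cite{KhL,Ro1} is generated by orthogonal idempotents $e(w)$ for words $w\in I^d$, commuting elements $y_1,\dots,y_d$, and elements $\psi_1,\dots,\psi_{d-1}$. The $\psi_t$ satisfy deformed braid relations, distant ones commute, and
\begin{equation}\label{eq:rel}
\begin{gathered}
\psi_te(w)=e(s_tw)\psi_t,\qquad \psi_t^2e(w)=Q_{w_tw_{t+1}}(y_t,y_{t+1})e(w),\\
\bigl(\psi_tf-(s_tf)\psi_t\bigr)e(w)=\delta_{w_t,w_{t+1}}\frac{f-s_tf}{y_{t+1}-y_t}\,e(w)\qquad(f\in\C[y]).
\end{gathered}
\end{equation}
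It is graded by $\deg y_te(w)=(\alpha_{w_t},\alpha_{w_t})$ and $\deg\psi_te(w)=-(\alpha_{w_t},\alpha_{w_{t+1}})$, and it has an anti-involution $*$ fixing the generators. Since the Dynkin diagram is a tree, other normalizations of the $Q_{ij}$ give isomorphic algebras. So does reading words in the opposite direction.

Unless marked with a hat, modules are finite-dimensional and the $y_t$ act nilpotently. We call $w$ a \emph{word of} $X$ if $e(w)X\neq0$. The induction product is denoted by $\circ$. It is exact, and the words of $X\circ Y$ are the shuffles of words of $X$ and $Y$. Let $L(i)$ be the one-dimensional module with word $(i)$, and let $\mathbf1$ be the trivial $R_0$-module. We use the following facts from \cite{KhL,LV}.
\begin{enumerate}
\item[(K1)] A simple module is determined by the dimensions of its weight spaces $e(w)X$, and it is self-dual with respect to $*$. For all modules, $(X\circ Y)^*\cong Y^*\circ X^*$.
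\item[(K2)] Let $X$ be simple. Then $L(i)\circ X$ has a simple head $\tf_iX$. Let $e_iX$ be the $R_{d-1}$-module formed by the weight spaces of words beginning with $i$. If it is nonzero, it has a simple socle $\te_iX$. The operators $\te_i$ and $\tf_i$ are mutually inverse.
\item[(K3)] Let $X$ be simple, and let $j$ be maximal such that a word of $X$ begins with $i^j$. The weight spaces of these words form the simple module $L(i)^{\circ j}\boxtimes\te_i^{\,j}X$.
\item[(K4)] Let $X$ be simple and $i\ge2$. Suppose that the words of $X$ contain neither $i$ nor $i-1$, and contain $i+1$ at least twice. Then no word of the simple head of $X\circ L(i)^{\circ2}$ begins with $i$. This is a case of the jump lemma of \cite[Section 6]{LV}.
\item[(K5)] For $\Lambda\in\Z_{\ge0}^I$, let $R_d^\Lambda$ be the quotient of $R_d$ by the elements $y_d^{\Lambda_{w_d}}e(w)$. A simple module is an $R^\Lambda_d$-module if, for each $i$, none of its words ends with $i^{\Lambda_i+1}$.
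\end{enumerate}

\subsection{Translation functors}

Let $\cO$ be the half-integer part of the BGG category of $\q(n)$. As in \cite{BD2}, we keep one of its two summands exchanged by the parity shift. It is an abelian category of finite length, with simple objects $L(a)$ and $\End L(a)=\C$. Tensoring with the natural module and its dual, and taking direct summands, gives exact biadjoint functors $F_i,E_i$ for $i\ge0$. We use those with $i\in I$.

Make $\Z$ a crystal with an arrow $j\to j+1$ of colour $|j|$ for every $j$, and make $\Z^n$ its $n$-th tensor power. The operators $\tf_i$ on $\Z^n$ are computed by the signature rule. The next theorem is part of the statement that $\cO$ is a tensor product categorification in the sense of \cite{LW}.

\begin{thm}[{\cite{BD2}, \cite{LW}}]\label{thm:BD}
The following hold.
\begin{enumerate}
\item The functors $E_i,F_i$, $i\in I$, define an integrable $2$-representation of type $C_r$ on $\cO$, in which the $y_t$ act nilpotently.
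\item The module $E_iM(a)$ has a filtration with one quotient $M(b)$ for each $b$ obtained by subtracting $1$ from an entry of $a$ that lies in $\{1+i,1-i\}$.
\item If $\tf_ia$ is defined, then $F_iL(a)$ has simple head and socle $L(\tf_ia)$. Otherwise $F_iL(a)=0$. The same holds for $E_i$ and $\te_i$.
\end{enumerate}
\end{thm}

For $w\in I^d$, put $F_w=F_{w_1}\cdots F_{w_d}$ and $E_w=E_{w_d}\cdots E_{w_1}$. By the defining relations of a $2$-representation, $E_iF_jM\cong F_jE_iM$ for $i\ne j$, and $E_iF_iM$ is a direct summand of the sum of $F_iE_iM$ and some copies of $M$. We refer to these as the \emph{commutation relations}. We also need Rouquier's theorem on minimal categorifications, in the following form.

\begin{thm}[{\cite[Section 5]{Ro1}, \cite[Section 4]{Ro2}, \cite{KK}}]\label{thm:Ro}
Let $S\in\cO$ be simple with $E_iS=0$ for all $i\in I$. Let $\Lambda_i$ be the value of its $C_r$-weight on the $i$-th simple coroot. Then the action of $R_d$ induces an isomorphism $R_d^\Lambda\cong\End\bigl(\bigoplus_{w\in I^d}F_wS\bigr)$.
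\end{thm}

\subsection{Signed counts}

An integer-valued function belongs to $\GapP$ if it is a signed count of objects of polynomial size, where the objects and their signs are recognized in polynomial time. This is the usual meaning of a signed combinatorial formula. Weights, words and matrix entries are written in unary.

We use the following results of \cite{FFK}. The class $\GapP$ is closed under subtraction, under sums over all strings of polynomial length, and under products of polynomially many factors. The class $\SPP$ consists of the languages whose indicator function is in $\GapP$. The class $\PP$ consists of the languages $\{x: g(x)>0\}$ with $g\in\GapP$. One has $\PP^{\SPP}=\PP$. Therefore, if $\PP=\SPP$, then the whole counting hierarchy $\PP\subset\PP^{\PP}\subset\cdots$ equals $\SPP$. Such a collapse is generally believed not to occur.

The permanent is universal for signed counts, by Valiant's construction.

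\begin{thm}[{\cite{Va}; see \cite[Chapter 2]{Bu}}]\label{thm:Va}
For each $g\in\GapP$, there is a polynomial time algorithm which produces from $x$ a square integer matrix $A_x$, with bounded entries, such that $\per A_x$ is a nonzero multiple of $g(x)$.
\end{thm}

\section{Products of segments}

In this section, we compute some weight multiplicities of simple $R_d$-modules by Schubert calculus, and we locate these modules in the crystal.

\subsection{Arrangements of segments}

A \emph{segment} is an interval of colours $\sigma=[b,a]$ with $b\le a$ and $a\ge1$. We call $a$ its \emph{top} and $b$ its \emph{bottom}, and we identify $\sigma$ with the decreasing word $(a,a-1,\dots,b)$. For distinct segments, write
\[
[b,a]\prec[b',a']\quad\text{if}\quad b\le b'\le a\le a'.
\]
Two distinct segments for which neither $\sigma\prec\sigma'$ nor $\sigma'\prec\sigma$ holds are called \emph{incomparable}. They are either disjoint, or \emph{nested} with different tops and different bottoms. Two segments are \emph{adjacent} if the bottom of one exceeds the top of the other by $1$. For incomparable segments, put
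\[
q_{\sigma\sigma'}(x,x')=\begin{cases}x-x'&\text{if they are adjacent},\\ x+x'&\text{if they are nested and their bottoms are $0$ and $1$},\\ 1&\text{otherwise}.\end{cases}
\]

\begin{defn}
An \emph{arrangement} is a finite sequence of segments in which every copy of $\sigma$ precedes every copy of $\sigma'$ whenever $\sigma\prec\sigma'$. It is \emph{grouped} if the copies of each segment are consecutive. The word $w$ of an arrangement $\bw$ is the concatenation of its segments. It is thereby divided into \emph{blocks}.
\end{defn}

\begin{lem}\label{lem:blocks}
If a shuffle of the segments of an arrangement $\bw$ has word $w$, then each block is filled by a single copy of the corresponding segment.
\end{lem}

\begin{proof}
Let $\sigma=[b,a]$ be the first segment of $\bw$. In the shuffle, the last letter of the first block belongs to a copy of some $\sigma'=[b',a']$. The first letter of this copy also lies in the first block, so $b'\le b\le a'\le a$. Since $\sigma'\prec\sigma$ is impossible, we have $\sigma'=\sigma$, and this copy fills the block. Remove it and use induction.
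\end{proof}

For a segment $\sigma$, let $\hat L(\sigma)$ be the module $\C[z]$ concentrated in the word $\sigma$, on which all $\psi_t$ act by zero. A letter of nonzero colour has \emph{content} $z$, a letter of colour $0$ has content $z^2$, and $y_t$ acts by the content of the $t$-th letter. The relations hold because the letters are distinct and $Q_{i+1,i}$ vanishes on consecutive contents. This module is graded, with $\deg z=2$. Put $L(\sigma)=\hat L(\sigma)/(z)$.

Fix a grouped arrangement $\bu=(\sigma_1,\dots,\sigma_N)$, and put
\[
\hat\Delta=\hat L(\sigma_1)\circ\dots\circ\hat L(\sigma_N),\qquad \Delta(\bu)=\hat\Delta/(z_1,\dots,z_N)=L(\sigma_1)\circ\dots\circ L(\sigma_N).
\]
Let $v$ be the standard generator. The module $\hat\Delta$ is free over $\C[z_1,\dots,z_N]$, with a basis $\psi_Tv$ indexed by the shuffles $T$ of the $N$ segments. Here $\psi_T$ is the product of the $\psi_t$ along any chosen reduced expression of $T$.

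\begin{lem}\label{lem:semi}
Over the field $\C(z_1,\dots,z_N)$, the module $\hat\Delta$ has a basis $v_T$ such that $y_t$ acts on $v_T$ by the content of the $t$-th letter of $T$. Suppose that the letters in places $t,t+1$ of $T$ have colours $i,j$ and contents $y,y'$.
\begin{enumerate}
\item If they come from the same copy of a segment, then $\psi_tv_T=0$.
\item Otherwise $\psi_t$ preserves the span of $v_T$ and $v_{s_tT}$. The product of its two off-diagonal entries is $Q_{ij}(y,y')$ if $i\neq j$, and is $-(y-y')^{-2}$ if $i=j$.
\end{enumerate}
\end{lem}

\begin{proof}
The $y_t$ are triangular in the basis $\psi_Tv$, with the contents on the diagonal. A shuffle is determined by its sequences of colours and contents, so there is an eigenbasis $v_T$. Put $c=(y'-y)^{-1}$ if $i=j$, and $c=0$ otherwise. By \eqref{eq:rel}, the vector $\psi_tv_T-cv_T$ lies in the eigenspace with the colours and contents in places $t,t+1$ exchanged. In case (1) this eigenspace is zero, and $i\neq j$. In case (2) it is spanned by $v_{s_tT}$, and the product of the off-diagonal entries is read off from the formula for $\psi_t^2$.
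\end{proof}

\subsection{Crossing two blocks}

Let $\bw$ be any arrangement of the segments of $\bu$. Let $x_p$ act on $e(w)\hat\Delta$ as the operator $y_t$ at the first letter of the $p$-th block. By Lemma \ref{lem:blocks}, its eigenvalue on $v_T$ is the parameter $z_j$ of the copy which fills that block.

Let $\sigma,\sigma'$ be the segments in places $p,p+1$. Let $\tau$ be $e(w)$ multiplied on the left by the product of the $\psi_t$ along a reduced expression of the permutation exchanging these two blocks. Any two such expressions differ only by commutations. So $\tau$ is well defined, and $\tau^*$ is the element which exchanges the blocks back.

\begin{lem}\label{lem:cross}
The following hold on $e(w)\hat\Delta$.
\begin{enumerate}
\item If $\sigma$ and $\sigma'$ are incomparable, then $\tau^*\tau=\pm q_{\sigma\sigma'}(x_p,x_{p+1})$.
\item If $\sigma=\sigma'$, then $\tau^2=0$, the operator $\tau$ commutes with the polynomials in the $x_j$ which are symmetric in $x_p,x_{p+1}$, and $\tau x_p-x_{p+1}\tau$ is a nonzero constant.
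\end{enumerate}
\end{lem}

\begin{proof}
In both cases, exchanging the two segments gives an arrangement. Let $T$ have word $w$, let $z,z'$ be the parameters in the two blocks, and let $T'$ be $T$ with these blocks exchanged. By Lemma \ref{lem:semi}, $\tau v_T$ involves only shuffles which agree with $T$ outside the two blocks. By Lemma \ref{lem:blocks}, it is a multiple of $v_{T'}$ in case (1), and a combination of $v_T$ and $v_{T'}$ in case (2).

The coefficient of $v_{T'}$ in $\tau v_T$ is the product of the off-diagonal entries met along the reduced expression. Multiplying it by the coefficient of $v_T$ in $\tau^*v_{T'}$, we get one factor from Lemma \ref{lem:semi}(2) for each pair of letters $(i,j)\in\sigma\times\sigma'$. Their product is
\begin{equation}\label{eq:prod}
\pm(z-z')^{J-2B}(z+z')^{J_0-2B_0}.
\end{equation}
Here $J$ counts the pairs with $|i-j|=1$, $J_0$ those with $\{i,j\}=\{0,1\}$, $B$ those with $i=j$, and $B_0$ those with $i=j=0$.

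For nested segments we have $J=2B$ and $B_0=0$, while $J_0$ is $1$ if the bottoms are $0$ and $1$, and is $0$ otherwise. For disjoint segments we have $B=B_0=J_0=0$, while $J$ is $1$ if they are adjacent, and is $0$ otherwise. This proves (1).

Now let $\sigma=\sigma'$. Then $\tau^*=\tau$, and \eqref{eq:prod} equals $\pm(z-z')^{-2}$. The shuffles which agree with $T$ outside the two blocks span a copy of $\hat L(\sigma)\circ\hat L(\sigma)$ with scalars extended. Indeed, this module maps to their span by Frobenius reciprocity, and the map is bijective because the off-diagonal entries are nonzero. So we may compute in the case $N=2$.

The sum of the simple roots in $\sigma$ is a short root, so $\deg\tau=-2$. The space $e(w)\hat\Delta$ is free over $\C[z,z']$ on $v$ and $\tau v$, and so it has no elements of degree $-4$. Hence $\tau^2v=0$, and $\tau^2=0$. The matrix of $\tau$ in the basis $v_T,v_{T'}$ is thus nilpotent, and the product of its off-diagonal entries is $\pm(z-z')^{-2}$. Its diagonal entries are therefore $\kappa/(z-z')$ and $\kappa/(z'-z)$ for a constant $\kappa\neq0$. This gives $\tau x_p-x_{p+1}\tau=\kappa$. Symmetric polynomials act on the span of $v_T,v_{T'}$ by scalars, so they commute with $\tau$.
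\end{proof}

\subsection{The rank formula}

Let $W\subset S_N$ be the group permuting the places of equal segments in $\bu$. Let $H$ be the quotient of $\C[x_1,\dots,x_N]$ by the ideal generated by the $W$-invariants of positive degree. This is the cohomology ring of a product of flag varieties. It has dimension $|W|$, and its socle is its one-dimensional top degree component.

Given another arrangement $\bw$ of the same segments, match the copies of each segment in $\bu$ and in $\bw$ in their order of appearance. Call a pair $p<p'$ an \emph{inversion} if the copies in places $p,p'$ of $\bu$ appear in the opposite order in $\bw$. Their segments are then incomparable. Put
\[
\cE(\bu,\bw)=\prod_{\text{inversions }p<p'}q_{\sigma_p\sigma_{p'}}(x_p,x_{p'})\in H.
\]

\begin{thm}\label{thm:rank}
Let $\bu$ be a grouped arrangement.
\begin{enumerate}
\item The module $\Delta(\bu)$ has a simple head $X(\bu)$, and $e(u)X(\bu)=e(u)\Delta(\bu)$ is a free $H$-module of rank one.
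\item For every arrangement $\bw$ of the same segments, $\dim e(w)X(\bu)$ equals the rank of multiplication by $\cE(\bu,\bw)$ on $H$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\Delta=\Delta(\bu)$. By Lemma \ref{lem:blocks}, $\dim e(u)\Delta=|W|$. A $W$-invariant polynomial $f(x)$ acts on $e(u)\hat\Delta$ as $f(z)$, so $H$ acts on $e(u)\Delta$.

Let $Y$ be a nonzero quotient of $\Delta$. Since $v$ generates $\Delta$, we have $e(u)Y\neq0$. We claim that the annihilator of $e(u)Y$ in $\C[x]$ is stable under the divided difference operator $\partial_p$ whenever $\sigma_p=\sigma_{p+1}$. Let $f$ be in the annihilator, and write $f=g+x_ph$, where $g$ and $h=\partial_pf$ are symmetric in $x_p,x_{p+1}$. By Lemma \ref{lem:cross}(2), on $e(u)Y$ we have
\[
0=\tau f-f\tau=h\bigl((x_{p+1}-x_p)\tau+\kappa\bigr).
\]
Multiplying on the right by $\tau$ gives $h\tau=0$. The displayed equation then gives $h=0$, as claimed.

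A product of divided differences takes the socle of $H$ onto the constants. So the socle does not annihilate $e(u)Y$, and $e(u)Y$ contains a free $H$-module. Comparing dimensions, we see that $e(u)Y=e(u)\Delta\cong H$. Thus every proper submodule of $\Delta$ has zero $u$-weight space, and so does their sum. This proves (1).

For (2), pass from $\bu$ to $\bw$ by exchanging neighbouring segments, once for each inversion. Every intermediate sequence is an arrangement. Let $\tau$ be the product of the corresponding crossings. By Lemma \ref{lem:cross}(1), $\tau^*\tau$ acts on $e(u)\Delta$ as $\pm\cE(\bu,\bw)$.

By Lemma \ref{lem:blocks}, every shuffle with word $w$ is a permutation of equal blocks of $u$, followed by the block permutation underlying $\tau$. The lengths of these two permutations add, since the first moves only letters of equal segments past each other, and the second only letters of distinct segments. The basis $\psi_Tv$ therefore shows that $e(w)\Delta=\tau e(u)\Delta$. Hence $e(w)X=\tau e(u)X$, where $X=X(\bu)$.

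By (K1), $X$ has a nondegenerate bilinear form for which $*$ is the adjoint. The form is nondegenerate on each weight space. So $\dim e(w)X$ is the rank of the form $\langle\tau\xi,\tau\xi'\rangle=\langle\xi,\tau^*\tau\xi'\rangle$ on $e(u)X$, and this is the rank of $\tau^*\tau$ on $e(u)X\cong H$.
\end{proof}

\begin{example}
Take segments of length one, with $u=(1,1,2,2)$ and $w=(1,2,1,2)$. Then $H=\C[x_1,x_3]/(x_1^2,x_3^2)$ and $\cE=x_2-x_3=-(x_1+x_3)$. So $\dim e(u)X=4$ and $\dim e(w)X=2$.
\end{example}

\subsection{The position in the crystal}

The following lemma will allow us to name the corresponding $\q(n)$-module.

\begin{lem}\label{lem:string}
Let $\bu$ be a grouped arrangement.
\begin{enumerate}
\item Cut $\bu$ into consecutive pieces $\bu_1,\dots,\bu_s$ without separating equal segments. Then $X(\bu)$ is a quotient of $X(\bu_1)\circ\dots\circ X(\bu_s)$.
\item Suppose that $\bu$ consists of $j$ copies of $\sigma=[b,a]$, followed by an arrangement $\bu'$ of other segments. If no word of $X(\bu')$ begins with a letter of $\sigma$, then
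\[
X(\bu)=\tf_a^{\,j}\tf_{a-1}^{\,j}\cdots\tf_b^{\,j}X(\bu').
\]
\end{enumerate}
\end{lem}

\begin{proof}
The product in (1) is a nonzero quotient of $\Delta(\bu)$, which has simple head $X(\bu)$.

For (2), put $Y_i=L([b,i])^{\circ j}$ for $b\le i\le a$, and $Y_{b-1}=\mathbf1$. Here $L([0,0])$ means $L(0)$. We first check that $Y_i$ is simple. For $i=b$ this is part of (K3). For $i>b$, Theorem \ref{thm:rank}(1) shows that $Y_i$ has a simple head, which occurs once as a composition factor. By (K1), $Y_i$ is self-dual, so its socle is isomorphic to its head. Hence it is simple.

Comparing weight spaces and using (K1) and (K3), we get $\te_i^{\,j}Y_i\cong Y_{i-1}$. So $Y_i$ is a quotient of $L(i)^{\circ j}\circ Y_{i-1}$. Put $Z_i=Y_i\circ X(\bu')$. Then $Z_i$ is a quotient of $L(i)^{\circ j}\circ Z_{i-1}$, and no word of $Z_{i-1}$ begins with $i$. In this last product, no word begins with $i^{j+1}$, and the words beginning with $i^j$ form the generating subspace $L(i)^{\circ j}\boxtimes Z_{i-1}$. By (K3), if $Y$ is a simple quotient of $Z_i$, then $\te_i^{\,j}Y$ is a simple quotient of $Z_{i-1}$.

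By (1), $X(\bu)$ is a quotient of $Z_a$. Applying the previous step for $i=a,\dots,b$, we arrive at $Z_{b-1}=X(\bu')$.
\end{proof}

\section{Realization of the permanent}

In this section, we construct two arrangements for which $\cE(\bu,\bw)$ is a permanent times a generator of the socle of $H$.

\subsection{From a matrix to a graph}

A \emph{marked graph} is a finite nonempty multigraph $\Gamma$, without loops or isolated vertices, together with positive integers $d_v\in\{1,\deg v-1\}$ whose sum is the number of edges. Let $c(\Gamma)$ be the coefficient of $\prod_vt_v^{d_v}$ in the graph polynomial $\prod_{\text{edges }vv'}(t_v-t_{v'})$ of \cite{AT}. It is defined up to sign.

\begin{lem}\label{lem:graph}
From a square integer matrix $A$, one can construct in polynomial time a marked graph with $c(\Gamma)=\pm\per A$.
\end{lem}

\begin{proof}
Write each entry $A_{ij}$ as a sum of at least two terms $\pm1$. Take a vertex for each row and for each column, with variables $t_i$ and $t'_j$. For each term $-1$ of $A_{ij}$, join row $i$ to column $j$ by an edge. For each term $+1$, join them by a path of length two through a new vertex. Mark each row vertex by its degree minus one, and all other vertices by $1$. The marks add up to the number of edges.

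The coefficient of $t$ in $(t_i-t)(t-t'_j)$ is $t_i+t'_j$. So after extracting the new vertices, each term $\epsilon=\pm1$ of $A_{ij}$ contributes $t_i+\epsilon t'_j$. Extracting the required power of $t_i$ leaves $\sum_jA_{ij}t'_j$. The coefficient of $\prod_jt'_j$ in the product of these sums is $\per A$.
\end{proof}

\subsection{From a graph to two arrangements}

Let $\Gamma$ be a marked graph with $K$ half-edges. Number the half-edges $k=1,\dots,K$ so that those at each vertex are consecutive. Call $k$ \emph{linked} if $k-1$ is at the same vertex. Call $k$ \emph{heavy} if its vertex has $d_v>1$ and $k$ is neither the first nor the last half-edge there. A vertex $v$ has $d_v-1$ heavy half-edges. Number the edges $e=1,\dots,K/2$, and choose a bijection $k\mapsto p(k)$ which sends the two halves of $e$ to $2e-1$ and $2e$.

Put $r=8K+5$ and $c_k=4K+4k$. The table lists the segments and assigns a \emph{time} to each copy. The number of copies of a segment is the number of times listed.
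\[
\begin{array}{|l|l|l|}\hline
\text{segment}&\text{colours}&\text{times of the copies}\\ \hline\hline
\varphi_p,\ p=2e-1&[1,3p]&(1,10e),\ (1,10e+5)\\
\varphi_p,\ p=2e&[0,3p]&(1,10e+2),\ (1,10e+7)\\
\beta_p,\ p=p(k)\in\{2e-1,2e\}&\{3p+1\}&(1,10e+3),\ (2,10k+1)\\
\gamma_k&[3p(k)+2,\,c_k-3]&(2,10k),\ (2,10k+5)\\
\eta_k&\{c_k-2\}&(2,10k+2),\ (3,10k+7)\\
\theta_k&\{c_k-1\}&(3,10k+6),\ (3,10k+12)\\
\nu_k,\ k\text{ not heavy}&[c_k,c_k+3]&(3,o_k),\ (3,10k+11)\\
\nu_k,\ k\text{ heavy}&[c_k,c_k+3]&(3,o_k),\ (3,10k+5),\ (3,10k+11)\\
\pi_k,\ \text{only for }k\text{ heavy}&\{c_k+4\}&(3,10k+3)\\ \hline
\end{array}
\]
Here $o_k=10k$ if $k$ is linked, and $o_k=10k+2$ otherwise. Informally, the $\nu_k$ at a vertex form a chain which represents that vertex. The segments $\theta_k,\eta_k,\gamma_k,\beta_{p(k)},\varphi_{p(k)}$ form a cable running from $\nu_k$ down to the long root, where the two halves of each edge are joined.

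Let $\bw$ list all the copies in lexicographic order of their times, with ties broken arbitrarily. Let $\bu$ be the grouped sequence which begins with
\[
\varphi_1,\beta_1,\ \varphi_2,\beta_2,\ \dots,\ \varphi_K,\beta_K,\ \gamma_1,\eta_1
\]
and continues with
\[
\gamma_{k+1},\ \eta_{k+1},\ \pi_k,\ \nu_k,\ \theta_k\qquad\text{for }k=1,\dots,K.
\]
Each segment is repeated the prescribed number of times, and undefined segments are omitted.

For a segment $\sigma$, let $h(\sigma)\in H$ be the variable of its first copy in $\bu$, and let $h'(\sigma)$ be minus the variable of its last copy. The ring $H$ is the tensor product of one factor for each segment. If there is one copy, then $h=h'=0$. If there are two, then $h=h'$ and $h^2=0$. If there are three, then $h^3=h'^3=0$ and $h^2h'=hh'^2\ne0$. Let $\int$ be the tensor product of the top degree functionals, normalized in these three cases by $\int1=1$, $\int h=1$ and $\int h^2h'=1$.

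\begin{lem}\label{lem:layout}
The sequences $\bu$ and $\bw$ are arrangements, and
\begin{equation}\label{eq:class}
\cE(\bu,\bw)=\pm\prod_e\bigl(h(\varphi_{2e-1})-h(\varphi_{2e})\bigr)\prod_kC_k\prod_{k\text{ linked}}\bigl(h'(\nu_{k-1})+h(\nu_k)\bigr)\prod_{k\text{ heavy}}h(\nu_k),
\end{equation}
where, with $p=p(k)$,
\begin{multline*}
C_k=\bigl(h(\varphi_p)+h(\beta_p)\bigr)\bigl(h(\beta_p)+h(\gamma_k)\bigr)\bigl(h(\gamma_k)+h(\eta_k)\bigr)\\
\times\bigl(h(\eta_k)+h(\theta_k)\bigr)\bigl(h(\theta_k)+h'(\nu_k)\bigr).
\end{multline*}
\end{lem}

\begin{proof}
From the column of colours, the relations $\prec$ are the following:
\begin{itemize}
\item $\varphi_p\prec\varphi_{p'}$ for $p<p'$, except when $p$ is odd and $p'$ is even;
\item $\varphi_p\prec\gamma_k$ for $p>p(k)$;
\item $\gamma_k\prec\gamma_l$ for $k<l$ with $p(k)<p(l)$;
\item $\gamma_{k+1}\prec\nu_k$, \ $\nu_k\prec\theta_{k+1}$ \ and \ $\pi_k\prec\nu_{k+1}$.
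\end{itemize}
In each case, all copies of the first segment precede all copies of the second, both in $\bu$ and in time. So $\bu$ and $\bw$ are arrangements.

The nested pairs with bottoms $1$ and $0$ are $(\varphi_p,\varphi_{p'})$ with $p<p'$, $p$ odd and $p'$ even. They have no inversions unless $(p,p')=(2e-1,2e)$. In that case the only inversion is between the last copy of $\varphi_{2e-1}$ and the first copy of $\varphi_{2e}$. It contributes $-h(\varphi_{2e-1})+h(\varphi_{2e})$.

The adjacent pairs, each written in its order in $\bu$, are
\[
(\varphi_p,\beta_p),\ (\beta_{p(k)},\gamma_k),\ (\gamma_k,\eta_k),\ (\eta_k,\theta_k),\ (\nu_k,\theta_k),\ (\pi_k,\nu_k),\ (\nu_{k-1},\nu_k),\ (\pi_{k-1},\theta_k).
\]
By the column of times, the last pair has no inversions, and neither does $(\nu_{k-1},\nu_k)$ when $k$ is not linked. Every other pair $(\sigma,\sigma')$ in this list has exactly one inversion, between the last copy of $\sigma$ and the first copy of $\sigma'$. It contributes $-\bigl(h'(\sigma)+h(\sigma')\bigr)$. All remaining inversions contribute $1$. Since $h'(\pi_k)=0$, we obtain \eqref{eq:class}.
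\end{proof}

\begin{lem}\label{lem:integral}
The class $\cE(\bu,\bw)$ lies in the top degree of $H$, and $\int\cE(\bu,\bw)=\pm c(\Gamma)$.
\end{lem}

\begin{proof}
Let $V$ be the number of vertices. The number of heavy half-edges is $D=\sum_v(d_v-1)=K/2-V$. The top degree of $H$ is $6K+2D$. The number of linear factors in \eqref{eq:class} is $K/2+5K+(K-V)+D$, which is the same.

We integrate one segment at a time. For a segment with two copies, $\int(\xi+h)(h+\xi')=\xi+\xi'$. Integrating over $\beta_{p(k)},\gamma_k,\eta_k,\theta_k$ therefore turns $C_k$ into $h(\varphi_{p(k)})+h'(\nu_k)$. Next, if $h_1,h_2$ belong to two segments with two copies each, then
\[
\int(\xi+h_1)(h_1-h_2)(h_2+\xi')=\xi-\xi'.
\]
So integrating over the $\varphi_p$ leaves the factor $\pm\bigl(h'(\nu_k)-h'(\nu_l)\bigr)$ for each edge with halves $k,l$.

Expand the product of these factors, and fix a vertex $v$. Each term contains $\prod_{k\in U}h'(\nu_k)$ for some set $U$ of half-edges at $v$. It suffices to show that this monomial, multiplied by the linked and heavy factors at $v$, integrates to $1$ if $|U|=d_v$ and to $0$ otherwise. Indeed, the total is then $\pm c(\Gamma)$ by the definition of $c(\Gamma)$.

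The vanishing for $|U|\ne d_v$ holds by degree. Let $|U|=d_v$. The half-edges at $v$ form a path, with one link for each linked factor. Expanding the linked factors amounts to directing each link towards one of its ends. Say that $k$ \emph{receives} each link directed towards it, and receives one further unit if $k\in U$.

A half-edge which is not heavy contributes $1$ if it receives one unit, and $0$ otherwise. A heavy half-edge has the extra factor $h$, and can receive $h$ from its left link, $h'$ from its right link and $h'$ from $U$. It contributes $1$ if it receives any two of these, and $0$ otherwise.

If $d_v=1$, then every half-edge must receive one unit. This forces all links to point away from the element of $U$. If $d_v=\deg v-1$, then every half-edge must receive all but one of its possible units. This forces all links to point towards the half-edge which is not in $U$. In both cases exactly one term survives, and it equals $1$.
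\end{proof}

\begin{lem}\label{lem:label}
Let $u^\flat$ be the word obtained by listing the distinct segments in the order of $\bu$, and replacing a segment $[b,a]$ having $j$ copies by $a^j(a-1)^j\cdots b^j$. If $u^\flat=(i_1,\dots,i_d)$, then $X(\bu)=\tf_{i_1}\cdots\tf_{i_d}\mathbf1$.
\end{lem}

\begin{proof}
Let $\sigma$ be a segment of $\bu$, and let $\bu'$ be the part of $\bu$ after its last copy. By Lemma \ref{lem:string}(2) and induction, it suffices to show that no word of $X(\bu')$ begins with a letter of $\sigma$.

Cut $\bu'$ into pieces consisting of equal segments, except that $\nu_l$ and $\theta_l$ are kept in one piece whenever both occur in $\bu'$. The simple module of such a piece is the head of $L(\nu_l)^{\circ j}\circ L(c_l-1)^{\circ2}$, where $j\ge2$ and $L(\nu_l)^{\circ j}$ is simple. By (K4), none of its words begins with $c_l-1$. So by Lemma \ref{lem:string}(1), each word of $X(\bu')$ begins with the top of a segment of $\bu'$, and this segment is not a $\theta_l$ with $\nu_l$ in $\bu'$.

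In $\bu$, the tops increase once the $\pi_k$ and $\theta_k$ are deleted. Checking these two families separately, we find that the top of a later segment lies in an earlier segment $\sigma$ in only two cases. The top of $\theta_k$ lies in $\sigma=\gamma_{k+1}$ and in $\sigma=\nu_{k-1}$. In both cases $\nu_k$ occurs in $\bu'$, so the top of $\theta_k$ has been excluded.
\end{proof}

We can now prove the main result for quiver Hecke algebras.

\begin{thm}\label{thm:KLR}
There is a polynomial time algorithm which, given a square integer matrix $A$, produces a rank $r$ and two words $(i_1,\dots,i_d),\,w\in I^d$ such that the simple module $X=\tf_{i_1}\cdots\tf_{i_d}\mathbf1$ of type $C_r$ satisfies
\[
\dim e(w)X=\begin{cases}1&\text{if }\per A\ne0,\\0&\text{if }\per A=0.\end{cases}
\]
\end{thm}

\begin{proof}
Apply the construction above to the graph of Lemma \ref{lem:graph}. There are $O(K)$ segments, each of length $O(K)$, so the words have polynomial length. By Lemma \ref{lem:label}, $X=X(\bu)$. By Lemma \ref{lem:integral}, $\cE(\bu,\bw)$ is $\pm\per A$ times a generator of the socle of $H$. Multiplication by this generator has rank one, and the claim follows from Theorem \ref{thm:rank}(2).
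\end{proof}

\begin{rem}
The only minus signs inside the factors of \eqref{eq:class} come from the case $q_{\sigma\sigma'}=x+x'$. That case exists only because $Q_{01}$ is quadratic in one variable, and it has no counterpart in type $A$.
\end{rem}

\section{The irreducible character problem}

In this section, we transfer Theorem \ref{thm:KLR} to category $\cO$, and we derive its consequences for character formulas.

\subsection{Translation functors on simple modules}

The following lemma is a standard consequence of Theorem \ref{thm:Ro}. We include a proof.

\begin{lem}\label{lem:transfer}
Let $S=L(c)$ and $\Lambda$ be as in Theorem \ref{thm:Ro}, and suppose that $X=\tf_{i_1}\cdots\tf_{i_d}\mathbf1$ is an $R^\Lambda_d$-module. Then $a=\tf_{i_1}\cdots\tf_{i_d}c$ is defined, and for every $w\in I^d$ the module $E_wL(a)$ is a direct sum of $\dim e(w)X$ copies of $S$.
\end{lem}

\begin{proof}
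Put $P_d=\bigoplus_{w\in I^d}F_wS$. Let $\cA_d$ be the category of subquotients of finite sums of copies of $P_d$, and let $\cA_{-1}=0$. By exactness and the commutation relations, $F_i\cA_d\subset\cA_{d+1}$ and $E_i\cA_d\subset\cA_{d-1}$. The objects of $\cA_0$ are sums of copies of $S$. Hence the functor
\[
G(M)=\Hom(P_d,M)=\bigoplus_{w\in I^d}\Hom(S,E_wM)
\]
is exact on $\cA_d$. By Theorem \ref{thm:Ro} and the anti-involution $*$, it takes values in $R_d^\Lambda$-modules. Moreover, $E_wM$ is a sum of $\dim e(w)G(M)$ copies of $S$, and $G(E_iM)=e_iG(M)$.

Since $P_d$ is projective in $\cA_d$, the functor $G$ sends simple objects to simple modules or to zero, and every simple $R_d^\Lambda$-module arises in this way. Choose a simple $L\in\cA_d$ with $G(L)\cong X$. It remains to show that $L=L(a)$. We use induction on $d$, the case $d=0$ being clear.

We first note that $G(M)=0$ implies $G(F_iM)=0$ for $M\in\cA_{d-1}$. Indeed, for $w\in I^d$, the commutation relations show that $E_wF_iM$ is a summand of a sum of $F_iE_wM$ and of objects $E_{w'}M$ with $w'\in I^{d-1}$. All of these are zero.

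Now put $i=i_1$. Since $e_iX\neq0$, we have $E_iL\ne0$. Let $L'$ be the simple socle of $E_iL$. By Theorem \ref{thm:BD}(3), $L$ is the head of $F_iL'$. So $G(L')\ne0$ by the previous paragraph. Thus $G(L')$ is a simple submodule of $e_iX$, and it equals $\te_iX$ by (K2). By induction $L'=L(\tf_{i_2}\cdots\tf_{i_d}c)$, and so $L=L(a)$.
\end{proof}

\begin{thm}\label{thm:main}
There is a polynomial time algorithm which, given a square integer matrix $A$, produces an even integer $n$, elements $a,c\in\Z^n$ and a word $w$ such that, as $\q(n)$-modules,
\[
E_wL(a)\cong\begin{cases}L(c)&\text{if }\per A\ne0,\\0&\text{if }\per A=0.\end{cases}
\]
\end{thm}

\begin{proof}
Take $r$, $(i_1,\dots,i_d)$, $w$ and $X$ from Theorem \ref{thm:KLR}. For $i\in I$, consider the sequence $(1-r,2-r,\dots,-i)$. Read in one of its two directions, depending on the convention for tensor products of crystals, it is a highest weight element for the colours in $I$. Its weight is the $i$-th fundamental weight.

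Let $c$ be the concatenation of $2d$ copies of each of these $r$ sequences. Its length $n$ is even and polynomially bounded. It is a highest weight element with $\Lambda_i=2d$ for all $i\in I$. By Theorem \ref{thm:BD}(3), $E_iL(c)=0$ for $i\in I$. By (K5), $X$ is an $R_d^\Lambda$-module. Compute $a=\tf_{i_1}\cdots\tf_{i_d}c$ by the signature rule, and apply Lemma \ref{lem:transfer}.
\end{proof}

\subsection{Signed formulas}

We regard $m$ and $\ell$ as functions of a pair $a,b\in\Z^n$, where $n$ is part of the input. The elements of an interval $\{b':b\le b'\le a\}$ have polynomial size, and chains in the interval have polynomial length.

\begin{thm}\label{thm:gap}
If the multiplicities $m(a,b)=[M(a):L(b)]$ for $\q(n)$, or the coefficients $\ell(a,b)$ of the irreducible characters, form a function in $\GapP$, then the counting hierarchy collapses to $\SPP$.
\end{thm}

\begin{proof}
An entry of the inverse of a unitriangular matrix is an alternating sum, over chains, of products of its entries. So if one of $m,\ell$ is in $\GapP$, then both are.

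Given $A$, take $a,c,w$ from Theorem \ref{thm:main}, and put $\chi(M)=[E_wM:L(c)]$. By Theorem \ref{thm:BD}(2),
\[
\chi(M(b))=\sum_{b'}n_w(b,b')\,m(b',c),
\]
where $n_w(b,b')$ counts the ways of passing from $b$ to $b'$ by successively lowering entries as prescribed by $w$. This is a function in $\GapP$.

If $\chi(M(b))\ne0$, then every partial sum of $b$ is at least the corresponding partial sum of $c$. Let $\Omega$ be the set of $b\le a$ with this property. It is finite, its elements have polynomial size, and it is closed upwards in $\{b:b\le a\}$. The function $\chi$ is additive and nonnegative, so it vanishes on $L(b)$ for $b\le a$ outside $\Omega$. Inverting $m$ on $\Omega$, we get
\[
\chi(L(a))=\sum_{b\in\Omega}\sum_{b'}\ell(a,b)\,n_w(b,b')\,m(b',c).
\]
The right-hand side is a function of $A$ in $\GapP$. By Theorem \ref{thm:main}, the left-hand side is the indicator function of $\per A\ne0$.

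By Theorem \ref{thm:Va}, for every $g\in\GapP$ the indicator function of $g(x)=0$ is now in $\GapP$. Apply this to $(x,j)\mapsto g(x)-j$, with $j$ written in binary, and sum over all positive $j$ up to an exponential bound for $g$. This shows that the indicator function of $g(x)>0$ is in $\GapP$. Hence $\PP=\SPP$, and the counting hierarchy collapses.
\end{proof}

\begin{rem}
The same conclusion holds if the normalized weight multiplicities $\dim L(a)_{\lambda_b}/\dim L(a)_{\lambda_a}$ are in $\GapP$. Indeed, one obtains $\ell$ from them by multiplying by $\prod_{\alpha>0}(1-e^{-\alpha})/(1+e^{-\alpha})$, whose coefficients are in $\GapP$. By Theorem \ref{thm:KLR} and the last paragraph of the proof, it also holds if the weight multiplicities of the simple modules $\tf_{i_1}\cdots\tf_{i_d}\mathbf1$ over quiver Hecke algebras of type $C$ are in $\GapP$.
\end{rem}

\subsection{Kazhdan--Lusztig algorithms}

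We allow any bar involution whose own entries have a signed combinatorial formula.

\begin{defn}
A \emph{Kazhdan--Lusztig algorithm} for the half-integer blocks of $\q(n)$ consists of matrices $R(a,b)$ and $P(a,b)$ over $\Z[v,v^{-1}]$, for all even $n$, which are unitriangular for $\le$ and satisfy the following conditions.
\begin{enumerate}
\item The exponents occurring in $R(a,b)$ are polynomially bounded, and the coefficient $R_j(a,b)$ of $v^j$ is a function of $(a,b,j)$ in $\GapP$.
\item We have $P(a,b)\in v\Z[v]$ for $b<a$, and $\overline P=PR$, where $\overline v=v^{-1}$.
\item The specialization of $P$ at $v=1$ is $m$ or $\ell$.
\end{enumerate}
\end{defn}

Replacing $v$ by $-v$ or $v^{-1}$, or multiplying by $R$ on the other side, makes no difference below. Condition (1) is mild. For instance, it holds for the bar involutions on the tensor spaces of \cite{Br1,CKW}, which are products of $\binom n2$ explicit operators, each acting on two tensor factors.

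\begin{cor}\label{cor:KL}
Unless the counting hierarchy collapses to $\SPP$, there is no Kazhdan--Lusztig algorithm for the half-integer blocks of $\q(n)$.
\end{cor}

\begin{proof}
We unfold the recursion, as in Brenti's formula for the classical polynomials \cite{Bre}. Let $b<a$. By (2), $-P(a,b)$ is the part of $\sum_{b<b'\le a}P(a,b')R(b',b)$ in positive powers of $v$. Iterating, we obtain
\[
P(a,b)\big|_{v=1}=\sum(-1)^s\prod_{t=1}^sR_{j_t}(b_{t-1},b_t).
\]
The sum is over all chains $a=b_0>b_1>\dots>b_s=b$ and all integers $j_1,\dots,j_s$ such that $j_1+\dots+j_t>0$ for every $t$. By (1), this is a function in $\GapP$. Now apply (3) and Theorem \ref{thm:gap}.
\end{proof}

\end{document}
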